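\documentclass{amsart}
\usepackage{amssymb,mathtools,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}

\newcommand{\bb}{\mathbb{B}}
\newcommand{\bc}{\mathbb{C}}
\newcommand{\bh}{\mathbb{H}}
\newcommand{\bn}{\mathbb{N}}
\newcommand{\br}{\mathbb{R}}
\newcommand{\bz}{\mathbb{Z}}
\newcommand{\cb}{\mathcal{B}}
\newcommand{\cd}{\mathcal{D}}
\newcommand{\cl}{\mathcal{L}}
\newcommand{\cp}{\mathcal{P}}
\newcommand{\ct}{\mathcal{T}}
\newcommand{\modm}{\mathcal{M}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\re}{Re}

\begin{document}

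\title{Super volumes and the tenfold way}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The volumes of moduli spaces of oriented super Riemann surfaces satisfy a recursion which is tied to the generalised Br\'ezin-Gross-Witten tau function, and to one of the ten symmetry classes of random matrices. Stanford and Witten conjectured that all ten classes arise once non-orientable super surfaces are included. For the eight classes with time reversal symmetry they checked the lowest order term. We prove the conjecture for all ten classes and all topologies: the Berezin volumes solve the loop equations of the predicted ensemble. In six classes the volumes diverge, and we show that the divergence is absorbed by a single constant in the density of eigenvalues. In the other two time reversal invariant classes the volumes converge to zero, as predicted. Ramond punctures account for the index of the three chiral ensembles.
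\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

After a Laplace transform, Mirzakhani's recursion for Weil-Petersson volumes \cite{MirSim} becomes the system of loop equations of a random Hermitian matrix \cite{EOrWei}. This fact underlies the duality between Jackiw-Teitelboim gravity and a matrix integral \cite{SSSJTG}. Hermitian matrices form one of ten symmetry classes of random matrices \cite{AZiNon,DysThr}, and Stanford and Witten \cite{SWiJTG} conjectured that super geometry produces all ten. There are two natural ways to weight spin structures on oriented surfaces, and eight ways to weight pin$^-$ structures on unoriented surfaces. Each of the ten resulting families of super volumes should solve the loop equations of one class.

The oriented cases were derived heuristically in \cite{SWiJTG}. One of them has non-zero volumes, and there the recursion was proven by Norbury \cite{NorEnu} for volumes defined by an Euler class. Alexandrov and Norbury \cite{ANoSup} extended it to Ramond punctures using the generalised Br\'ezin-Gross-Witten tau function, and Johnson \cite{JohRam} later gave a spectral curve for their volumes. These proofs use intersection theory, which is not available for non-orientable surfaces. In the eight unoriented cases, Stanford and Witten matched the contribution of a single crosscap. In six of them a divergence prevented any comparison at higher order. In the other two they predicted that all higher volumes vanish.

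In this paper we prove the conjecture in all ten cases, for every genus and any number of boundary components and Ramond punctures. The volumes are Berezin integrals over the super moduli spaces themselves.

We label the cases by pairs $(r,N)$, where $r=1$ for oriented surfaces and $r=2$ for unoriented surfaces.
\[
\begin{array}{c|cc|cccccccc}
r&1&1&2&2&2&2&2&2&2&2\\
N&0&1&0&1&2&3&4&5&6&7\\ \hline
\text{class}&\rm A&\rm AIII&\rm AI&\rm BDI&\rm D&\rm DIII&\rm AII&\rm CII&\rm C&\rm CI\\
\beta&2&2&1&1&2&4&4&4&2&1\\
\alpha&-&1&-&0&0&1&-&3&2&1
\end{array}
\]
In the {\em Dyson} cases, $N\equiv0\bmod4$, the eigenvalues $\lambda_i\in\br$ have joint density $\prod_{i<j}|\lambda_i-\lambda_j|^\beta\prod_i e^{-U(\lambda_i)}$ for a polynomial $U$. In the other cases the spectrum consists of pairs $\pm\lambda_i$ and $\nu$ zeros, the polynomial $U$ is even, and the $\lambda_i>0$ have density $\prod_{i<j}|\lambda_i^2-\lambda_j^2|^\beta\prod_i\lambda_i^{\alpha+\beta\nu}e^{-U(\lambda_i)}$. We take $\nu=0$ except in the {\em chiral} cases, $N\equiv 1\bmod 4$. Define real numbers $\fa,\fb$ by
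\begin{equation}\label{clock}
\fb+i\fa=\frac{r-1}{\sqrt2}\,e^{\pi iN/4}.
\end{equation}
Let $W_n(z_1,\dots,z_n)$ be the cumulants of $\varkappa\sum_\lambda(z-i\lambda)^{-1}$, summed over the spectrum, where $\varkappa^2=r\beta$ in the Dyson cases and $\varkappa^2=r\beta/2$ otherwise. After a polynomial is added to $W_1$, they satisfy the {\em loop equations}. These state that, for $K=\{2,\dots,n\}$, the function
\begin{align}\label{loop}
&W_{n+1}(z,z,z_K)+\sum_{I\sqcup J=K}W_{|I|+1}(z,z_I)W_{|J|+1}(z,z_J)-2\Big(\fb\frac{\partial}{\partial z}+\frac{\fa}{z}\Big)W_n(z,z_K)\\
&\qquad+2r\sum_{j\in K}\Pi_j\frac{\partial}{\partial z_j}\frac{W_{n-1}(z,z_{K\setminus j})-W_{n-1}(z_K)}{z-z_j}+\delta_{n,1}\frac{s^2}{z^2}\nonumber
\end{align}
of $z\in\bc\setminus i\br$ extends to an entire function. Here $s^2=-\varkappa^2\nu^2$. The operator $\Pi_j$ is the identity in the Dyson cases, and otherwise takes the odd part in $z_j$. We recall the derivation in Section~\ref{sec:curve}.

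On the geometric side, let $\Sigma$ be a surface of genus $g\in\frac12\bn$, where a crosscap counts $\frac12$, with $n\geq1$ boundary components and $m$ Ramond punctures, and $2g-2+n+m>0$. Punctures are allowed in the chiral cases only. The moduli space $\widehat\modm_\Sigma(\vec L)$ of super hyperbolic structures with boundary lengths $\vec L$ carries the torsion measure $\mu_\Sigma$ of \cite{SWiJTG}, and the Arf-Brown invariant $w$ of the pin$^-$ structure. Section~\ref{sec:vol} gives the definitions. Fix a smooth function $\chi:\br\to[0,1]$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For $\delta>0$ define
\begin{equation}\label{vol}
\widehat V^{(m)}_{g,n}(\vec L;\delta):=2^{-g}\sum_\Sigma\int_{\widehat\modm_\Sigma(\vec L)}\chi_\delta\,w^N\mu_\Sigma,\qquad\chi_\delta=\prod_\gamma\chi(\ell_\gamma/\delta),
\end{equation}
where $\gamma$ runs over the interior simple closed geodesics and $\ell_\gamma$ is the super length. The integrand has compact support, so the Berezin integral is unambiguous.

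We let each $L_j$ take both signs. In the Dyson cases, $L_j$ stands for a Neveu-Schwarz boundary of length $|L_j|$ plus $\sgn(L_j)$ times a Ramond boundary of that length. In the other cases it stands for the Neveu-Schwarz boundary alone. Put
\[\Lambda=\int_0^1\chi\Big(\frac{b}{2\delta}\Big)\frac{db}{b}=\log\frac1\delta+\text{constant}\qquad(\delta\text{ small}).\]
Theorem~\ref{main} below asserts that \eqref{vol} is asymptotic to a polynomial $\widehat V^{(m)}_{g,n}(\vec L)$ in $\Lambda$. Assemble these polynomials into
\[\Psi_n(\vec L):=\Psi_n^0(\vec L)+|L_1\cdots L_n|\sum_{g,m}\hbar^{2g-2+n+m}\frac{s^m}{m!}\widehat V^{(m)}_{g,n}(\vec L).\]
The unstable terms come from the M\"obius band and the annulus:
\[\Psi_1^0(L)=\frac{\fb}{\sinh(|L|/4)}+\fa,\qquad\Psi_2^0(L_1,L_2)=2r\,\Pi_2\,|L_1|\,\delta(L_1+L_2),\]
and $\Psi^0_n=0$ for $n>2$. Outside the Dyson cases, $\Pi_j$ acts on functions of $L_j$ by taking the even part. On each half-line, $1/\sinh(b/4)$ denotes the distribution
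\begin{equation}\label{fp}
\varphi\longmapsto\int_0^\infty\Big(\frac{\varphi(b)}{\sinh(b/4)}-\frac{4\varphi(0)}{b}1_{b<1}\Big)db+4\Lambda\varphi(0).
\end{equation}
Let $\cl f(z)=\int_0^{\pm\infty}e^{-zL}f(L)dL$ for $\pm\re z>0$, applied in each variable, and define
\begin{equation}\label{W}
W_n:=\delta_{n,1}\hbar^{-1}y(z_1)+\cl\Psi_n\big|_{\hbar\mapsto-\hbar},\qquad y(z)=\sgn(\re z)\cos(2\pi z).
\end{equation}
The jump of $y$ across $i\br$ corresponds to the eigenvalue density $\cosh(2\pi\lambda)$.

\begin{theorem}\label{main}
The following hold in each of the ten cases.
\begin{enumerate}
\item There is a polynomial $\widehat V^{(m)}_{g,n}(\vec L)$ in $\Lambda$, of degree at most $2g$ and independent of $\chi$, such that $\widehat V^{(m)}_{g,n}(\vec L;\delta)=\widehat V^{(m)}_{g,n}(\vec L)+O(\delta^c)$ as $\delta\to0$, for some $c>0$. It is independent of $\Lambda$ when $\beta=2$.
\item The series \eqref{W} satisfy the loop equations \eqref{loop} to all orders in $\hbar$. They are the only solution with the same terms of order $\hbar^{-1}$ and $\hbar^0$ whose higher coefficients are each $O(|\re z_1|^{-1}+|\re z_1|^{-k})$ for some $k$.
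\end{enumerate}
\end{theorem}

The parameter $\Lambda$ enters the terms of order $\hbar^{-1}$ and $\hbar^0$ only by adding $4\fb\Lambda\sgn(\re z)$ to $W_1$. Hence all the divergences, in every genus, amount to adding one constant to the density of eigenvalues.

Theorem~\ref{main} is deduced from a recursion. Define
\[H(t)=\frac{1}{4\pi\cosh(t/4)}.\]

\begin{theorem}\label{rec}
The volumes are determined by
\begin{equation}\label{eq:rec}
\sgn(L)\,(\Psi_n-\Psi_n^0)(L,L_K)=\hbar\int_{-\infty}^\infty H(L-t)f_n(t,L_K)\,dt,
\end{equation}
where
\begin{align*}
f_n(t,L_K)={}&\frac12\int_0^tP_n(x,t-x,L_K)\,dx+r\sum_{j\in K}\Pi_j\big(L_j\Psi_{n-1}(t+L_j,L_{K\setminus j})\big)\\
&+\fb\,t\,\Psi_n(t,L_K)-\fa\int_0^t\Psi_n(x,L_K)\,dx+\delta_{n,1}\frac{s^2t}{2},\\
P_n(x,y,L_K)={}&\Psi_{n+1}(x,y,L_K)+\sum_{I\sqcup J=K}\Psi_{|I|+1}(x,L_I)\Psi_{|J|+1}(y,L_J).
\end{align*}
\end{theorem}

\begin{corollary}\label{cor}
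In the classes {\rm A}, {\rm D} and {\rm C}, all of the volumes \eqref{vol} converge to zero. In the class {\rm AIII} they converge to the spin class intersection numbers of \cite{ANoSup},
\[\widehat V^{(m)}_{g,n}(\vec L)=\int_{\overline\modm_{g,n+m}}\Omega_{g,n+m}^{(1^n,0^m)}\exp\Big(2\pi^2\kappa_1+\frac12\sum_{j=1}^nL_j^2\psi_j\Big).\]
\end{corollary}

The proof follows the strategy of Mirzakhani, whose super version was proposed in \cite{SWiJTG}. The gluing formulae and the two pants kernels, which we rederive, are found there. A super McShane identity was proven for the once-punctured torus by Huang, Penner and Zeitlin \cite{HPZSup}. For classical non-orientable surfaces, the measure and the McShane identity are due to Norbury \cite{NorLen} and the cutoff to Gendulphe \cite{GenWha}. Stanford \cite{StaMir} matched the kernels of the resulting recursion with the orthogonal loop equations, and we borrow his way of organising its terms. See \cite{GGOVol} for classical volumes in Euler characteristic $-1$. The use of H\"older continuity to transport a McShane identity appears in the work of Labourie and McShane \cite{LMcCro}. The new ingredients here are the super kernel of the two-holed projective plane, the sum over pin$^-$ structures with Ramond punctures, and estimates that hold uniformly up to the boundary of moduli space.

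Section~\ref{sec:vol} defines the volumes. Section~\ref{sec:rec} proves Theorem~\ref{rec}, the first part of Theorem~\ref{main}, and Corollary~\ref{cor}. The final section passes to the loop equations.

\section{Super volumes of pin surfaces}\label{sec:vol}

In this section we define the moduli spaces, their measures and their weights, and describe how each behaves under cutting.

\subsection{Super hyperbolic surfaces}
Let $\bb$ be a finitely generated complex Grassmann algebra. The {\em body} of an element is its reduction modulo nilpotents. For even $x$ with non-zero body, $|x|$ denotes $x$ divided by the phase of its body. On vectors $v=(v_1,v_2|\theta)$, with $v_1,v_2$ even and $\theta$ odd, put
\[\langle v,v'\rangle=v_1v_2'-v_2v_1'+\theta\theta'.\]
Write $d(a)=\mathrm{diag}(a,a^{-1}|1)$ and $G_0=SL_2(\br)\cup d(i)SL_2(\br)$. Then $G_0/\pm1$ is the full isometry group of the upper half plane $\bh$. We view $F\in G_0$ as a frame at $Fi\in\bh$ that points towards $F\infty$.

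Let $G$ be the supergroup whose $\bb$-points are the even matrices that preserve $\langle\,,\rangle$ and have body in $G_0$. It is a form of $OSp(1|2)$, of dimension $3|2$. For $A\in G$ write $\tr A:=\str A+1$, so that $\tr d(a)=a+a^{-1}$.

A surface $\Sigma$ is always connected, with labeled oriented boundary components and labeled punctures. When $r=2$, the sum in \eqref{vol} is over all homeomorphism types of such surfaces. When $r=1$, it has only the term in which the boundary orientations come from an orientation of $\Sigma$.

\begin{definition}
A {\em super hyperbolic structure} is a homomorphism $\rho:\pi_1\Sigma\to G$ whose body $\rho_0$ lifts the holonomy of a hyperbolic metric with geodesic boundary and with cusps at the punctures. The holonomy around each puncture is required to have the form $x\mapsto x+v\langle v,x\rangle$.
\end{definition}

The quotient by conjugation is the super Teichm\"uller space $\widehat\ct_\Sigma$. Every point has stabiliser $\pm1$, which we ignore when integrating. The holonomy of a closed geodesic $\gamma$ is conjugate to $d(a)$, where
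\begin{equation}\label{length}
a=-i^{q(\gamma)}e^{\ell_\gamma/2},\qquad q(\gamma)\in\bz_4,
\end{equation}
and the body of $\ell_\gamma$ is the hyperbolic length. Fixing the boundary lengths, and dividing by the mapping classes that preserve labels and boundary orientations, gives the orbifold $\widehat\modm_\Sigma(\vec L)$.

The lift $\rho_0$ is a pin$^-$ structure. On simple closed curves, $q$ is its quadratic enhancement \cite{KTaPin}: it defines a function on $H_1(\Sigma,\bz_2)$ with $q(x+y)=q(x)+q(y)+2x\cdot y$. By \eqref{length}, a frame $F$ carried once around an embedded curve, always pointing along it, returns as $Fd(-i^{-q})$. One-sided curves have $q=\pm1$. A two-sided curve has {\em type} $\epsilon=i^q$, and is Neveu-Schwarz if $\epsilon=1$ and Ramond if $\epsilon=-1$. Punctures are Ramond. The total number of Ramond boundary components and punctures is even, and for each such choice of types there are $2^{2g}$ pin$^-$ structures.

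\subsection{The measure}
The first two columns identify $G$ with a space of pairs $(v,v')$ satisfying $\langle v,v'\rangle=1$. With $dv=|dv_1dv_2|\,d\theta$, the Haar density $dh$ is a constant multiple of $\delta(\langle v,v'\rangle-1)\,dv\,dv'$. The constant is fixed in Lemma~\ref{ranktwo}. This density is invariant under both translations and under inversion, since $\Ad h$ and $-1$ have determinant $\pm1$ on the even part of the Lie algebra and $1$ on the odd part.

The group $\pi_1\Sigma$ is freely generated by loops around the punctures and further elements with holonomies $h_1,\dots,h_k$. Define $\mu_\Sigma$ by
\begin{equation}\label{haar}
\frac{dh_1\cdots dh_k\,dv^{(1)}\cdots dv^{(m)}}{dh}=\mu_\Sigma\prod_{j=1}^n\sigma(L_j)\,dL_j,\qquad\sigma(L)=e^{L/4}-\epsilon e^{-L/4},
\end{equation}
where the left side is the quotient density on $\widehat\ct_\Sigma$, and $\epsilon$ is the type of the boundary component.

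The left side of \eqref{haar} is Reidemeister torsion \cite{SWiJTG,WitQua}. For any cell decomposition of $\Sigma$ it equals $\prod_{\rm edges}dh\prod_{\rm faces}\delta(h)/\prod_{\rm vertices}dh$, with the invariant density $dv$ in place of $\delta$ on a punctured face. Indeed, the invariance of $dh$ shows that this expression is unchanged by subdivisions and collapses. In particular $\mu_\Sigma$ does not depend on the generators. Its dependence on the vectors $v^{(j)}$ is treated in Section~\ref{weights}.

\begin{lemma}\label{glue}
Let $\Sigma'$ be obtained by cutting $\Sigma$ along an interior simple closed geodesic $\gamma$. If $\gamma$ is two-sided, of type $\epsilon$, length $\ell$ and twist $\tau$, then
\[\mu_\Sigma=\epsilon\,\mu_{\Sigma'}\,d\ell\,d\tau.\]
If $\gamma$ is one-sided, of length $b/2$, then
\[\mu_\Sigma=\frac12\Big(\frac{1}{\sinh(b/4)}-i^{q(\gamma)}\Big)\mu_{\Sigma'}\,db.\]
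\end{lemma}
\begin{proof}
If $A$ is conjugate to $d(a)$, then $\Ad A$ has even eigenvalues $1,a^{\pm2}$ and odd eigenvalues $a^{\pm1}$. Transverse to the centraliser of $A$, the Berezinian of $1-\Ad A$, with the absolute value taken on the even part, is
\begin{equation}\label{weyl}
\Delta(A)=\frac{|(\tr A)^2-4|}{2-\tr A}.
\end{equation}
For a two-sided curve this equals $\epsilon\,\sigma(\ell)^2$. Gluing two boundary components with holonomies $A$ and $A'$ adds an edge $h$ and a face. This multiplies \eqref{haar} by $dh\,\delta(A'^{-1}hAh^{-1})=\delta(\ell-\ell')\,d\tau/\Delta(A)$, which gives the first formula.

Closing a boundary component by a crosscap adds an edge $M$ and a face $M^2=A$. This divides \eqref{haar} by the Berezinian of $1+\Ad M$, which is $2|\tr M|^2/(2+\tr M)$. Here $\tr M=-2i^{q}\sinh(b/4)$, and $A$ is Neveu-Schwarz, so $\sigma(b)=2\sinh(b/4)$. The second formula follows.
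\end{proof}

\subsection{Weights}\label{weights}
A closed pin$^-$ surface has the Arf-Brown invariant
\[w=2^{-g}\sum_{x\in H_1(\Sigma,\bz_2)}i^{q(x)},\]
an eighth root of unity with $w^4=(-1)^{2g}$. In the Dyson cases we put $w^N=(-1)^{2g\cdot N/4}$ for all boundary types. In the other cases the boundary components are Neveu-Schwarz, and we fill them with discs.

To include punctures we use the following result of Debray and Gunningham \cite{DGuArf}: $w$ is the partition function of an invertible topological field theory of pin$^-$ surfaces, which assigns an even line to the Neveu-Schwarz circle and an odd line to the Ramond circle. It follows that $w$ is unchanged when we cut along a Neveu-Schwarz curve and fill in two discs. In particular a M\"obius band contributes the factor $e^{\pi iq/4}$, where $q=\pm1$.

A {\em decoration} of a puncture is a vector $v$ such that $x\mapsto x+v\langle v,x\rangle$ is the holonomy around it in one of the two directions. There are four decorations, $i^kv$. The frames whose first column is the body of $v$ identify a horocycle with a standard Ramond circle. After a generator of the odd line is fixed, the field theory therefore assigns a number $w$ to a decorated surface, antisymmetric in the punctures.

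\begin{lemma}\label{phase}
Replacing a decoration $v$ by $iv$ multiplies $w$ by $i$. The $2r$ ways of regluing a surface along a Ramond curve multiply $w$ by the $2r$ distinct $2r$-th roots of unity.
\end{lemma}
\begin{proof}
The replacement is an automorphism of the Ramond circle, so it acts on the odd line by a scalar. To find the scalar, join two decorated punctures to form a handle with core $\gamma$. Since $q(\gamma)=2$, the terms $x$ and $x+\gamma$ of $w$ cancel unless $x\cdot\gamma=1$. Such a class is represented by a multicurve that crosses the handle once. The replacement changes the frames $F$ used in the gluing to $Fd(i)$. A frame carried through the handle therefore returns with an extra factor $d(i^{-1})$, and $q(x)$ increases by $1$. So the scalar is $i$.

The four gluings along a Ramond curve differ by powers of this automorphism. The two oriented gluings differ by its square.
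\end{proof}

The same replacement multiplies $dv$ by $i^{-1}$, and the densities $dv^{(j)}$ anticommute. So $w^N\mu_\Sigma$ is independent of the decorations and symmetric in the punctures precisely when $N\equiv1\bmod 4$. This is the geometric reason that punctures occur only in the chiral cases.

For a disc with two punctures, put $\lambda=\langle v,v'\rangle$. Rescaling $v'$ by $\lambda$ shows that $dv\,dv'/dh$ is a locally constant multiple of $d|\lambda|$. The boundary has trace $2-\lambda^2=-2\cosh(L/2)$, so $d|\lambda|=\frac14\sigma(L)dL$. The volume of this disc is thus a non-zero constant. We choose the generator of the odd line so that $\widehat V_{0,1}^{(2)}=1$.

\subsection{Surfaces of Euler characteristic $-1$}
For $A,B\in G$ put
\[t_1=\tr A,\quad t_2=\tr B,\quad t_3=\tr AB,\quad t_4=\tr AB^{-1},\quad\zeta=t_1t_2-t_3-t_4.\]
Suppose that $A=d(a_1)$ and $B=hd(a_2)h^{-1}$, with $a_1,a_2$ as in \eqref{length}, and that the two axes have no common endpoint. Let $v,v'$ be the first two columns of $h$, and put $u=-v_1v_2'$, $u'=-v_2v_1'$ and $\eta=\theta\theta'$. Then $u'=1+u-\eta$.

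\begin{lemma}\label{ranktwo}
We have $\zeta=(t_1-2)(t_2-2)\eta$ and
\begin{equation}\label{u}
(a_1-a_1^{-1})(a_2-a_2^{-1})\,u'=(1-\eta)\big(a_1a_2+(a_1a_2)^{-1}\big)+\eta(t_1+t_2-2)-t_3.
\end{equation}
The same formula holds for $u$, with $a_1/a_2$ in place of $a_1a_2$ on the right. The density $dh$ can be normalised so that, for all such pairs,
\begin{equation}\label{fricke}
\frac{dA\,dB}{dh}=-\frac2\pi\,|dt_1\,dt_2\,dt_3|\,\frac{\partial}{\partial\zeta},
\end{equation}
where $\partial/\partial\zeta$ represents integration over the two odd variables.
\end{lemma}
\begin{proof}
The eigenprojections of $B$ are $x\mapsto v\langle x,v'\rangle$ and $x\mapsto v'\langle v,x\rangle$. Hence
\begin{align*}
t_3&=t_1+(a_2-1)\langle Av,v'\rangle+(a_2^{-1}-1)\langle v,Av'\rangle\\
&=-u\big(a_1a_2+(a_1a_2)^{-1}\big)+u'\big(a_1/a_2+a_2/a_1\big)+\eta(t_1+t_2-2).
\end{align*}
This gives \eqref{u}. Adding the same formula with $a_2$ inverted gives the value of $\zeta$.

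By \eqref{weyl}, $dA\,dB/dh$ is $\Delta(A)\Delta(B)\,d\ell_1d\ell_2$ times the quotient of $dh$ by the left and right actions of the diagonal subgroup. Use $\log|v_1|$ and $\log|v_2|$ as coordinates along the orbits. Both actions preserve $d\theta\,d\theta'$, so the quotient is a fixed multiple of
\[\delta(u'-u+\eta-1)\,|du\,du'|\,d\theta\,d\theta'=|du|\,d\theta\,d\theta'.\]
Finally, $d\ell_j=2|dt_j|/|t_j^2-4|^{1/2}$ and $|dt_3|=|t_1^2-4|^{1/2}|t_2^2-4|^{1/2}|du|$. The product is a fixed multiple of $|dt_1dt_2dt_3|\,\partial_\eta/((t_1-2)(t_2-2))$.
\end{proof}

\section{Recursive structure}\label{sec:rec}

\subsection{Gaps}\label{gaps}
We recall the geometry behind the classical McShane identity, from \cite{MirSim} and \cite[Section 2]{NorLen}. Take a hyperbolic surface whose first boundary component has length $x$. Follow the perpendicular geodesic from a point of this component until it meets itself or the boundary. By the Birman-Series theorem \cite{BSeGeo}, this happens for almost every starting point.

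A neighbourhood of the geodesic and of the boundary components it meets is isotopic to a subsurface with geodesic sides and embedded interior, which contains the geodesic. A side may be a cusp, or may double cover a one-sided geodesic. We call this subsurface, together with its kind from the following list, a {\em piece}.
\begin{itemize}
\item[(T)] A pair of pants with sides $x,y,z$, where the geodesic ends on another boundary component, of length $y$.
\item[(D)] A pair of pants with sides $x,y,z$, where the geodesic meets itself or returns to the first side.
\item[(E)] A two-holed projective plane with sides $x,z$. It contains exactly two one-sided simple closed geodesics $\gamma,\gamma'$. They meet once, and their lengths satisfy $2\sinh\frac\ell2\sinh\frac{\ell'}2=\cosh\frac x2+\cosh\frac z2$.
\end{itemize}
Up to finitely many points, the starting points that give a fixed piece form at most two intervals, called its {\em gap}. For (T), the gap is the orthogonal projection of the second side to the first. For (D), it is the complement of the projections of the other two sides. For (E), cut along $\gamma$ or along $\gamma'$ to get a pair of pants. The resulting projections of $\gamma$ and $\gamma'$ cover the first side, and the gap is their intersection. So if $T(x,y,z)$ is the length of the first gap, the other two have lengths
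\begin{equation}\label{DE}
D=x-T(x,y,z)-T(x,z,y),\qquad E=T(x,2\ell,z)+T(x,2\ell',z)-x.
\end{equation}
Explicitly, for classical surfaces,
\begin{equation}\label{classical}
\begin{gathered}
T=\log\frac{\cosh\frac z2+\cosh\frac{x+y}2}{\cosh\frac z2+\cosh\frac{x-y}2},\qquad
D=2\log\frac{e^{(y+z)/2}+e^{x/2}}{e^{(y+z)/2}+e^{-x/2}},\\
E=2\log\frac{e^{(\ell+\ell')/2}-e^{-x/2}}{e^{(\ell+\ell')/2}-e^{x/2}}.
\end{gathered}
\end{equation}

For a super pair of pants with holonomies $A$, $B$, $(AB)^{-1}$, we follow \cite{SWiJTG}. With $A$ diagonal, measure position along the first side by $\log|v_1/v_2|$, and let $T$ be the difference of its values on the two eigenvectors of $B$. In the notation of Lemma~\ref{ranktwo},
\[T=\log(u'/u).\]
Put $T=0$ if the second side is a cusp. Define $D$ and $E$ by \eqref{DE}.

\subsection{Kernel calculations}
Let $\mathsf T$ and $\mathsf D$ be the integrals of $T$ and $D$ over the moduli space of pairs of pants with sides $x,y,z>0$ of types $\epsilon_1,\epsilon_2,\epsilon_3$, where $\epsilon_1\epsilon_2\epsilon_3=1$. For $r=2$, let $\mathsf E$ be the integral of $2^{-1/2}Ew^N\mu$ over the moduli space of two-holed projective planes with sides $x,z$ of type $\epsilon$. Here $\epsilon=-1$ is allowed in the Dyson cases only, the mapping class group is trivial since the boundary is oriented, and we use $\ell$ as the even coordinate. For $r=1$ put $\mathsf E=0$. Write
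\[H_\epsilon(x,t)=H(x-t)-\epsilon H(x+t).\]

\begin{proposition}\label{kernels}
\begin{align*}
\epsilon_3\mathsf T(x,y,z)&=\tfrac12H_{\epsilon_1}(x,z-y)-\tfrac12\epsilon_2H_{\epsilon_1}(x,z+y),\\
\epsilon_1\mathsf D(x,y,z)&=H_{\epsilon_1}(x,y+z),\\
\epsilon\,\mathsf E(x,z)&=2\fb\,zH_\epsilon(x,z)-2\fa\int_z^\infty H_\epsilon(x,t)\,dt.
\end{align*}
\end{proposition}
\begin{proof}
For a side of length $L$ and type $\epsilon$, put $\omega(L)=\frac12(e^{L/4}+\epsilon e^{-L/4})$. Its trace $t$ satisfies $|dt|=\sigma(L)\omega(L)dL$. By \eqref{fricke}, a pair of pants has measure $-\frac2\pi\omega(x)\omega(y)\omega(z)\,\partial_\zeta$. By \eqref{u},
\[\frac{\partial\log u'}{\partial\zeta}=-\frac{a_1a_2+1}{(a_1-1)(a_2-1)\big(a_1a_2+(a_1a_2)^{-1}-t_3\big)}.\]
Substituting $a_1=-\epsilon_1e^{x/2}$, $a_2=-\epsilon_2e^{y/2}$ and $t_3=-2\epsilon_3\cosh\frac z2$, we find that the integral of $\log u'$ is
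\[\frac{\epsilon_3\,\omega(z)\big(e^{(x+y)/4}+\epsilon_3e^{-(x+y)/4}\big)}{8\pi\cosh\frac{x+y+z}4\cosh\frac{x+y-z}4}=\tfrac12H(x+y+z)+\tfrac12\epsilon_3H(x+y-z).\]
The integral of $\log u$ is obtained by changing the sign of $y$ and multiplying by $\epsilon_2$. This gives $\mathsf T$. Constants integrate to zero, so \eqref{DE} gives $\mathsf D$.

Now consider the two-holed projective plane. By Lemma~\ref{glue} and \eqref{clock}, the weighted sum over the two pin$^-$ structures of a crosscap is
\begin{equation}\label{crosscap}
\frac1{\sqrt2}\sum_{q=\pm1}e^{\pi iNq/4}\,\frac12\Big(\frac1{\sinh(b/4)}-i^q\Big)db=\Big(\frac{\fb}{\sinh(b/4)}+\fa\Big)db.
\end{equation}
So the first term of $E$ in \eqref{DE} contributes
\[I=\int_0^\infty\mathsf T(x,b,z)\Big(\frac{\fb}{\sinh(b/4)}+\fa\Big)db.\]
The second term would contribute $I$ if we used $\ell'$ as the even coordinate. The change of coordinate adds a boundary term, which we now compute.

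Let $A,B$ be the holonomies of $\gamma,\gamma'$. The sides have traces $t_3,t_4$, and $t_1t_2=t_3+t_4+\zeta$. By \eqref{fricke}, the measure is $-\frac2\pi\omega(x)\omega(z)\,d\log|t_1|\,\partial_\zeta$. At fixed $t_1$ we have $\partial_\zeta\log|t_2|=1/(t_3+t_4)$. The body of $T(x,2\ell',z)$ increases from $0$ to $x$ as $\ell'$ runs from $0$ to $\infty$. Hence the boundary term for each pin$^-$ structure is
\[-\frac2\pi\,\frac{\omega(x)\omega(z)\,x}{t_3+t_4}=\epsilon\,xH_{-\epsilon}(x,z).\]
The weights $2^{-1/2}w^N$ add up to $2\fb$, so
\begin{equation}\label{E}
\epsilon\,\mathsf E=2\fb\,xH_{-\epsilon}(x,z)+\int_0^\infty\big(H_\epsilon(x,z-b)-H_\epsilon(x,z+b)\big)\Big(\frac{\fb}{\sinh(b/4)}+\fa\Big)db.
\end{equation}
We have
\[\int_0^\infty\frac{H(t-b)-H(t+b)}{\sinh(b/4)}\,db=H(t)\int_0^\infty\Big(\tanh\frac{b+t}4-\tanh\frac{b-t}4\Big)db=2tH(t).\]
Applied at $t=z\mp x$, this shows that the coefficient of $\fb$ in the integral in \eqref{E} is $2zH_\epsilon(x,z)-2xH_{-\epsilon}(x,z)$. Its second term cancels the boundary term. If $\fa\neq0$ then $\epsilon=1$, so $H_\epsilon(x,t)$ is odd in $t$, and the coefficient of $\fa$ is $-2\int_z^\infty H_\epsilon(x,t)dt$.
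\end{proof}

\subsection{Bounded coordinates}
To integrate a McShane identity term by term, we need to control its dependence on the odd variables near the boundary of moduli space. Give $\bb$ the submultiplicative norm $\|\cdot\|$ that adds the absolute values of the coefficients. From here on, $c$ and $C$ are positive constants that depend only on $\Sigma$, its boundary lengths, and $\chi$. In an inequality, a length outside a norm means its body.

\begin{definition}
A super hyperbolic structure $\rho$ over $\bb$ is {\em $C$-tame} if there is a map $\phi:\bh\to G(\bb)$ with body $1$, not necessarily continuous, such that the super frames $\widehat F=\phi(Fi)F$, for $F\in G_0$, satisfy
\[\widehat{\rho_0(\gamma)F}=\rho(\gamma)\widehat F,\qquad\|\widehat F^{-1}\widehat{F'}\|\leq C\quad\text{when }\mathrm{dist}(Fi,F'i)\leq2.\]
\end{definition}

By Bers' theorem \cite{BusGeo}, whose proof does not use an orientation, every hyperbolic structure on $\Sigma$ can be cut into pairs of pants by geodesics of length at most a constant $B$. Some of these may be one-sided. Let $\cp$ be a pants decomposition, and consider the region where its curves have length at most $2B$. By the collar lemma, every interior simple closed geodesic shorter than some constant then belongs to $\cp$.

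\begin{proposition}\label{coord}
On this region the lengths and twists of $\cp$ can be completed by odd coordinates $\vartheta_j$ with the following properties, where $\bb$ is generated by the $\vartheta_j$.
\begin{enumerate}
\item For all real values of the lengths and twists, $\rho$ is $C$-tame.
\item We have $\mu_\Sigma=\mathsf m\,d\pi_\cp\prod d\vartheta_j$ with $\|\mathsf m\|\leq C$, where
\[d\pi_\cp=\prod_{\gamma\in\cp\text{ two-sided}}\frac{d\ell_\gamma\,d\tau_\gamma}{\ell_\gamma}\prod_{\gamma\in\cp\text{ one-sided}}\frac{d\ell_\gamma}{\ell_\gamma}.\]
\end{enumerate}
\end{proposition}
\begin{proof}
{\em Coordinates on a pair of pants.} Order the sides so that the third is Neveu-Schwarz. Define elements of $G$ by
\begin{align*}
n_+(x,\xi)v&=(v_1+xv_2+\xi\theta,\ v_2\,|\,\theta+\xi v_2),\\
n_-(x,\xi)v&=(v_1,\ v_2+xv_1-\xi\theta\,|\,\theta+\xi v_1).
\end{align*}
Taking one eigenvector of each as basis vectors puts the first two holonomies in the form
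\[A_1=d(a_1)n_+(1,\theta_1),\qquad A_2=n_-(k,\theta_2)d(a_2).\]
The entry $k$ is determined by
\[-2\cosh\tfrac{\ell_3}2=\tr A_1A_2=a_1a_2(1+k)+(a_1a_2)^{-1}+(a_1a_2+1)\theta_1\theta_2.\]
This family is smooth on the compact cube of side lengths, including $\ell_j=0$. A puncture corresponds to $\ell_j=\theta_j=0$. We put
\[\theta_j=\vartheta_j\ \text{ for a Neveu-Schwarz side},\qquad\theta_j=\ell_j^{1/2}\vartheta_j\ \text{ for a Ramond side}.\]

{\em The measure.} Consider the space of pairs consisting of an element of $G$ and an even line that it fixes. The Berezinian of its projection to $G$ is a smooth unit times $(1-a^2)/(1-a)$, hence a smooth unit times $\sigma(\ell)$. Also $\partial k/\partial\ell_3$ is a smooth unit times $\sigma(\ell_3)$. These three factors are divided out in \eqref{haar}. So the measure of the pair of pants is a multiple of $d\theta_1d\theta_2$ that is smooth on the closed cube. The same holds at a puncture, with $d\theta_j$ omitted, because $dv$ is smooth. For a Ramond side $d\theta_j=\ell_j^{-1/2}d\vartheta_j$, and a two-sided curve accounts for two sides. Lemma~\ref{glue} now gives (2).

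{\em Gluing.} For each side, with holonomy $A$ and body $A_0$, we choose $h$ with body $1$ such that $A=hA_0h^{-1}$. At a puncture take $h=1$. On a Neveu-Schwarz side, $A_0$ is non-central and $\tr A=\tr A_0\leq-2$. At such elements $1-\Ad$ has constant rank $2|2$, so conjugation is a submersion onto the level sets of $\tr$. We can therefore solve for $h$ order by order in the odd variables, smoothly on the closed cube. In particular $h$ is bounded. If the first side is Ramond, take
\[h=n_+\Big(0,\frac{a_1}{1-a_1}\theta_1\Big).\]
The second side is treated in the same way, after a bounded diagonal conjugation removes the nilpotent part of $k$. Conjugating by $h$ makes the holonomy of a side classical. We then glue the sides, or close them by crosscaps, exactly as in the classical Fenchel-Nielsen construction. This defines the coordinates.

{\em Tameness.} Remove from a pair of pants narrow standard half-collars and cusp neighbourhoods, so that what remains varies in a compact family. Put $\phi=1$ on a fundamental domain for what remains. Put $\phi=h$ on the axis of each side, on each Neveu-Schwarz half-collar, and on each cusp neighbourhood. Put $\phi=1$ on one fundamental sector $S_0$ of each open Ramond half-collar, adjacent to the chosen domain. Extend equivariantly. By compactness, the required bound holds except possibly inside the Ramond half-collars.

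Take the first side, with $a=a_1=e^{\ell/2}$. Then $A_0$ acts on $\bh$ by $p\mapsto a^2(p+1)$, and its axis is the vertical line over $a^2/(1-a^2)$. On the sector $A_0^jS_0$, equivariance gives
\[\phi=n_+\Big(0,\frac{a(1-a^j)}{1-a}\theta_1\Big).\]
A point of $S_0$ has height $Y$ with $c\leq Y\leq C/\ell$. It is within distance $2$ of $A_0^jS_0$ only if $|j|\leq CY$, and of the axis only if $Y\geq c/\ell$. In either case the value of $\phi$ there is $n_+(0,\lambda\theta_1)$ with $|\lambda|\leq CY$. In the upward frame at height $Y$, this becomes $n_+(0,Y^{-1/2}\lambda\theta_1)$. That is bounded, because $\|\theta_1\|=\ell^{1/2}$.

After the conjugation by $h$, the map $h^{-1}\phi$ equals $1$ on the axis. So the maps for the different pairs of pants glue, and they extend by constants over the funnels beyond the boundary. By the collar lemma, a segment of length $2$ crosses a bounded number of axes. This proves (1).
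\end{proof}

\subsection{The super McShane identity}
\begin{lemma}\label{holder}
Let $\rho$ be $C$-tame, and let $\gamma$ be a two-sided closed geodesic with a chosen side. Parametrise its axis by arc length $p$, and let $v_\pm$ be the eigenvectors of $\rho(\gamma)$ with eigenvalues $a^{\pm1}$. There is a function $X:\br\to\bb$ with the following properties.
\begin{enumerate}
\item Over one period, $X$ increases by the super length $\ell_\gamma$.
\item If the perpendicular ray at $p$ ends at an endpoint of a lift of a closed geodesic, with corresponding eigenvector $v$, then $X(p)=\log|\langle v,v_-\rangle/\langle v,v_+\rangle|$.
\item $\|X(p)-X(p')\|\leq C(|p-p'|^{1/4}+|p-p'|)$.
\end{enumerate}
In particular $\|\ell_\gamma\|\leq C(1+\ell_\gamma)$ for every closed geodesic $\gamma$.
\end{lemma}
\begin{proof}
Rescaling the generators of $\bb$ by a small constant changes norms by bounded factors. So we may assume that the nilpotent parts of the matrices $\widehat F^{-1}\widehat{F'}$ in the definition of tameness have norm at most a small constant $\eta_0$.

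Let $\cb$ be the ball of lines spanned by $(1,v_2|\theta)$ with $\|v_2\|+\|\theta\|\leq1$. For a frame $F$ put $F_j=Fd(e^{j/2})$. The matrix $\widehat F_j^{-1}\widehat F_{j+1}$ is within $\eta_0$ of $d(e^{1/2})$, which acts by $(v_2,\theta)\mapsto(e^{-1}v_2,e^{-1/2}\theta)$. It therefore maps $\cb$ into itself with Lipschitz constant $e^{-1/4}$, and moves the centre by $O(\eta_0)$. Hence the nested sets $\widehat F_j\cb$ shrink to a single line $\xi(F)$, which is within $O(\eta_0)$ of the centre in every frame $\widehat F_j$.

Suppose that $F_j^{-1}F'_{j'}$ is close to $d(u)$ for some $u$ with $1\leq|u|\leq e^{1/2}$. Then $\xi(F')\in\widehat F_j\cb$, so $\xi(F)$ and $\xi(F')$ are within $2e^{-j/4}$ of each other in the frame $\widehat F$. It follows that $\xi(F)$ depends only on the endpoint $F\infty$. It is equivariant, so at an endpoint of a lifted closed geodesic it is the eigenline with the correct body.

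Define $X(p)$ by the formula in (2), with $v$ spanning $\xi(F)$, where $F$ is the frame at $p$ pointing along the perpendicular ray. Then (1) and (2) hold. If $F'$ is the frame at a nearby point $p'$, then $F_j^{-1}F'_j=1+O(e^j|p-p'|)$. Taking $j=-\log|p-p'|-O(1)$ shows that $\xi(F)$ and $\xi(F')$ are within $C|p-p'|^{1/4}$ in the frame $\widehat F$. In that frame the lines of $v_\pm$ are within $O(\eta_0)$ of the two lines $(1,\pm1|0)$, so $X$ is a Lipschitz function of $\xi$ near the centre of $\cb$. This proves (3) for nearby points, and subdivision gives the general case.

The last claim follows from (1) and (3), applied to $\gamma^2$ if $\gamma$ is one-sided.
\end{proof}

\begin{proposition}\label{mcshane}
On a super hyperbolic surface, the sum of the gaps $T$, $D$ and $E$ over all pieces converges absolutely to the super length of the first boundary component. The same holds for every subsurface with geodesic boundary.
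\end{proposition}
\begin{proof}
By Proposition~\ref{coord} the structure is tame. By Lemma~\ref{holder}, each super gap is the increment of $X$ over the classical gap. The number of pieces whose curves have length at most $R$ is $O(R^d)$ for some $d$; see \eqref{count} below. By \eqref{classical}, gaps decay exponentially with that length, so Lemma~\ref{holder}(3) gives absolute convergence.

Remove the gaps of these $O(R^d)$ pieces. Since the gaps have full measure, what is left consists of $O(R^d)$ intervals of total length $O(e^{-cR})$. By Lemma~\ref{holder}(3), the total increment of $X$ over these intervals tends to zero.
\end{proof}

We iterate this identity until the whole surface is used up. Remove a piece, and append its new sides to the list of boundary components. For a piece of kind (D), use both orders of the two new sides, with half of the gap for each. Repeat on each remaining component of negative Euler characteristic. Call the outcome a {\em decomposition} $\cd$.

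The {\em cuffs} of $\cd$ are the interior geodesics along which its pieces are glued. Let $\ell(\cd)$ be the total length of the cuffs and of the curves $\gamma,\gamma'$ in the pieces of kind (E). Let $\Phi_\cd$ be the product, over the pieces, of the gap divided by the length $x$ of the first side.

\begin{lemma}\label{estimate}
Work in the coordinates of Proposition~\ref{coord}, and let $S\subset\cp$. Sum over the decompositions for which $S$ is the set of curves of $\cp$ that are not cuffs. Then
\begin{equation}\label{bound}
\sum_\cd\|\Phi_\cd\|\leq C\prod_{\gamma\in S}\ell_\gamma^{\,c}\prod_{\gamma\in S\text{ two-sided}}\ell_\gamma^{-1}\prod_{\gamma\in\cp\setminus S\text{ two-sided}}\ell_\gamma^{-7/8}.
\end{equation}
The sum of $\Phi_\cd$ over all decompositions is $1$.
\end{lemma}
\begin{proof}
Define the {\em excess} $\varepsilon$ of a piece to be the positive part of $z-x-y$, $y+z-x$ or $\ell+\ell'-x$, for the kinds (T), (D) and (E) respectively. By \eqref{classical}, the classical gap $J$ satisfies $J\leq x$ and $J\leq C(1+x)e^{-\varepsilon/2}$. By Lemma~\ref{holder}, the super gap has norm at most $C(J^{1/4}+J)$. We also have $\|1/x\|\leq C/x$. For short curves this holds because $x$ is a coordinate, and otherwise it follows from $\|x\|\leq C(1+x)$. So the factor of $\Phi_\cd$ coming from this piece has norm at most
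\[C\max(1,x^{-7/8})\,e^{-\varepsilon/16}.\]

Each new length is at most the excess plus a sum of earlier lengths, where for (E) we use $z\leq\ell+\ell'$. Hence $\ell(\cd)\leq C(1+\sum\varepsilon)$. A two-sided cuff is the first side of at most one piece, and a one-sided cuff never is. Therefore
\[\|\Phi_\cd\|\leq Ce^{-c\,\ell(\cd)}\prod_{\gamma\in\cp\setminus S\text{ two-sided}}\ell_\gamma^{-7/8}.\]

The curves counted in $\ell(\cd)$ include a pants decomposition, which determines $\cd$ up to boundedly many choices. A simple multicurve is determined by its Dehn-Thurston coordinates. These are the curves of $\cp$ that it contains, its intersection numbers with the others, and its twisting numbers about the two-sided curves that it crosses. There is no twisting number in a M\"obius band. For a multicurve of length at most $R\geq1$, the intersection numbers are at most $CR$, and the twisting number about $\gamma$ lies in an interval of length $CR/\ell_\gamma$; see \cite[Section 3]{MirGro}, applied on the orientation cover. So the decompositions in our sum satisfy
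\begin{equation}\label{count}
\#\{\cd:\ell(\cd)\leq R\}\leq CR^d\prod_{\gamma\in S\text{ two-sided}}\ell_\gamma^{-1}.
\end{equation}
Finally, each $\gamma\in S$ is crossed by a curve counted in $\ell(\cd)$. By the collar lemma, $\ell(\cd)\geq\log(1/\ell_\gamma)-C$. Summing over $\cd$ gives \eqref{bound}. The last claim follows by iterating Proposition~\ref{mcshane}, since the sum converges absolutely.
\end{proof}

\subsection{Proof of Theorem~\ref{rec}}
We prove the first part of Theorem~\ref{main} at the same time.

{\em Step 1: unfolding.} Write $\bar\chi=1-\chi$. The functions $\prod_{\gamma\in\cp}\bar\chi(\ell_\gamma/B)$, divided by their sum over all $\cp$, form an invariant partition of unity. The sum has body at least $1$, and has a bounded number of non-zero terms, because curves of length at most $2B$ do not cross very thin collars. By Lemma~\ref{holder}, the members of this partition have bounded norm. So Proposition~\ref{coord} gives, for every smooth even function $\Phi$ with compact support on $\widehat\modm_\Sigma(\vec L)$,
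\begin{equation}\label{L1}
\Big|\int\Phi\,w^N\mu_\Sigma\Big|\leq C\sum_\cp\int\|\Phi\|\,d\pi_\cp.
\end{equation}
The sum is over the finitely many topological types of $\cp$ and pin$^-$ structures. The integrals on the right are over $\ell_\gamma\leq2B$ and $0\leq\tau_\gamma\leq\ell_\gamma$.

Let $\chi_\cd$ be the product of $\chi(\ell_\gamma/\delta)$ over the cuffs of $\cd$, and put
\[\Phi_{R,R'}=\sum_\cd\chi_\cd\Phi_\cd\,\bar\chi\big(\ell(\cd)/R'\big)\prod_{\rm cuffs}\bar\chi(\ell_\gamma/R).\]
This sum is locally finite. It has compact support on the moduli space, since on the support of each term every simple closed geodesic is either a cuff or crosses a curve of bounded length. The factors involving $\bar\chi$ have bounded norm, by Lemma~\ref{holder}.

For small $\delta$, all curves shorter than $2\delta$ belong to $\cp$, so $\chi_\delta$ and $\chi_\cd$ have no nilpotent part in our coordinates. Their difference is at most $\chi_\cd$, and it vanishes unless some $\gamma\in S$ is shorter than $2\delta$. Now integrate \eqref{bound}, multiplied by $\chi_\cd$, against $d\pi_\cp$. A curve of $S$ gives $\ell^{c-1}d\ell$. A two-sided curve outside $S$ gives $\ell^{-7/8}d\ell$. A one-sided curve outside $S$ gives $d\ell/\ell$ on $\ell\geq\delta$. All of these are integrable. By \eqref{L1}, Lemma~\ref{estimate} and dominated convergence,
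\begin{equation}\label{error}
\limsup_{R,R'\to\infty}\Big|\int(\chi_\delta-\Phi_{R,R'})\,w^N\mu_\Sigma\Big|\leq C\delta^c|\log\delta|^{2g}.
\end{equation}

The integral of $\Phi_{R,R'}$ unfolds into a finite sum, over the topological types of $\cd$, of integrals of compactly supported functions on $\widehat\ct_\Sigma(\vec L)/\mathrm{Stab}(\cd)$. We may compute these in any coordinates. We use the lengths and twists of the cuffs, together with the moduli of the pieces. The measure then factorises by Lemma~\ref{glue}, and each gap depends only on its own piece.

{\em Step 2: the sum over pin$^-$ structures.} A piece with exactly one puncture has a single odd coordinate. The integrand is even in that coordinate, so the integral vanishes. Thus punctures occur only in twice-punctured discs. Such a disc is a piece with gap $x$ and volume $1$.

Suppose that we are not in a Dyson case, and that $\cd$ has a Ramond cuff. Every piece has an even number of Ramond geodesic sides, and the boundary of $\Sigma$ is Neveu-Schwarz. So the Ramond cuffs form cycles in the dual graph of $\cd$, and each is non-separating. Cut along the first of them and sum over the $2r$ ways of regluing. The genus, the measure and the integrand are the same for each. By Lemma~\ref{phase} the weights $w^N$ add up to zero, because $2r$ does not divide $N$. Thus Ramond cuffs contribute only in the Dyson cases.

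In every remaining term, $w^N$ is the product of the weights of the pieces and of the M\"obius bands around the one-sided cuffs. Let $k$ be the first Betti number of the dual graph. Each choice of pin$^-$ structures on the pieces and bands, with matching types, extends to $\Sigma$ in $2^k$ ways. Moreover $2(g-k)$ is the number of bands plus the number of pieces of kind (E). Hence the sum over pin$^-$ structures, with the factor $2^{-g}$, becomes a sum over the types of the cuffs, together with a sum $2^{-1/2}\sum_{q=\pm1}$ for each band and each piece of kind (E).

{\em Step 3: removing the cutoffs.} Let $R'\to\infty$. The function $E$ and its $\zeta$-derivative are integrable over the moduli of the piece, by \eqref{classical} and the proof of Proposition~\ref{kernels}. Derivatives falling on $\bar\chi(\ell(\cd)/R')$ are $O(1/R')$. So each piece contributes its kernel from Proposition~\ref{kernels}, divided by $x$. Each two-sided cuff contributes $\epsilon\,\chi(\ell/\delta)\,\ell\,d\ell$. Each one-sided cuff contributes $\chi(b/2\delta)$ times \eqref{crosscap}.

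After multiplication by $L_1\cdots L_n$, all of the denominators $x$ cancel. The kernels are smooth up to length zero. Together with their derivatives, they are bounded by a polynomial times $e^{-\varepsilon/4}$, where for $\mathsf E$ we now take $\varepsilon$ to be the positive part of $z-x$. So we are integrating a smooth function on a closed orthant, which decays exponentially with all of its derivatives. We may therefore let $R\to\infty$.

Now replace $\chi(\ell/\delta)$ by $1$ for each two-sided cuff, and replace the factor of each one-sided cuff by the distribution $\Psi_1^0$ defined through \eqref{fp}. The error is $O(\delta|\log\delta|^{2g})$. The result is a polynomial in $\Lambda$, whose degree is bounded by the number of one-sided cuffs and hence by $2g$. It is constant when $\fb=0$, that is, when $\beta=2$. Together with \eqref{error}, this proves the first part of Theorem~\ref{main}. The same integrals show that the stable terms of $\Psi_n$ are smooth on each closed orthant and grow at most polynomially.

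{\em Step 4: the recursion.} Group the terms according to their first piece. The orientation of the first boundary component orients the other sides of a pair of pants. For a piece of kind (E), we choose an orientation of the second side and divide by $2$. The complement of the piece is then an arbitrary surface with labeled oriented boundary, and the sum over its decompositions is its volume.

The complement may have M\"obius bands and annuli among its components. A band contributes \eqref{crosscap}, which is $\Psi_1^0$. An annulus has $r$ relative orientations of its ends, so it acts as the volume $r\epsilon\,\delta(x-y)/x$, which gives $\Psi_2^0$. In a piece of kind (T) there are likewise $r$ relative orientations of the second side. For positive lengths with specified types, we obtain
\begin{align*}
\hbar^{-1}(\Psi_n-\Psi_n^0)(L,L_K)={}&\frac12\sum_{\epsilon_2\epsilon_3=\epsilon_1}\int_0^\infty\!\!\int_0^\infty\epsilon_1\mathsf D(L,x,y)P_n(x,y,L_K)\,dx\,dy\\
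&+r\sum_{j\in K}L_j\int_0^\infty\epsilon_3\mathsf T(L,L_j,x)\Psi_{n-1}(x,L_{K\setminus j})\,dx\\
&+\frac12\int_0^\infty\epsilon_1\mathsf E(L,x)\Psi_n(x,L_K)\,dx+\delta_{n,1}\frac{s^2L}2.
\end{align*}
Here $\epsilon_1,\epsilon_2,\epsilon_3$ are the types of the sides of the piece. Outside the Dyson cases they all equal $1$.

It remains to insert Proposition~\ref{kernels} and pass to signed lengths. If $f(\pm t)=f^{\rm NS}(t)\pm f^{\rm R}(t)$ for $t>0$, then
\[\sum_\epsilon\int_0^\infty H_\epsilon(L,t)f^\epsilon(t)\,dt=\int_{-\infty}^\infty H(L-t)\sgn(t)f(t)\,dt.\]
This turns the terms containing $\mathsf D$ and $\mathsf E$ into the first, third and fourth terms of $f_n$. For the term containing $\mathsf T$, write
\begin{align*}
2\epsilon_3\mathsf T(L,L_j,x)={}&H(L+L_j-x)+\epsilon_3H(L+L_j+x)\\
&-\epsilon_2\big(H(L-L_j-x)+\epsilon_3H(L-L_j+x)\big).
\end{align*}
Summing over the allowed types gives $r\Pi_jL_j\int_\br H(L+L_j-x)\Psi_{n-1}(x,L_{K\setminus j})dx$, which is the second term of $f_n$. The last term follows from $\int_\br H(L-t)\,t\,dt=L$. This proves \eqref{eq:rec} for $L>0$. The case $L<0$ follows from $\epsilon H_\epsilon(L,t)=-H_\epsilon(-L,t)$. \qed

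\subsection{Volume calculations}
\begin{proof}[Proof of Corollary~\ref{cor}]
In the classes A, D and C, every term of $f_n$ of positive order in $\hbar$ contains a stable volume. By induction it is enough to treat Euler characteristic $-1$. A pair of pants has volume zero by \eqref{fricke}. In the class A, the terms of order $\hbar^0$ in $f_1$ and $f_2$ vanish, because $\Psi_1^0=0$ and $\Psi_2^0$ is supported on lengths of opposite sign. In the classes D and C we have $\fb=0$ and $\fa^2=\frac12$. At order $\hbar^0$,
\[f_1=\frac t4+\frac{\fa^2t}2-\fa^2t=0,\qquad f_2=\fa\int_0^t\Psi_2^0\,dx+2\fa\,\Pi_2L_2-\fa\int_0^t\Psi_2^0\,dx=0.\]

In the class AIII we have $\fa=\fb=0$. The terms of $P_n$ that contain $\Psi_2^0$ add $\mathsf D(L,L_j,x)$ to $\mathsf T(L,L_j,x)$, giving $\frac12(\mathsf D(L+L_j,x,0)+\mathsf D(L-L_j,x,0))$. They also produce the initial term $L/8$ in genus one. So \eqref{eq:rec} is the Stanford-Witten recursion, with the kernel normalised as in \cite{NorSup}. By \cite[Theorem 2]{ANoSup}, the spin class intersection numbers satisfy this recursion, which has a unique solution.
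\end{proof}

For $r=2$ and no punctures, the first step of the recursion gives
\[\widehat V_{\frac12,2}(L_1,L_2)=4\fb\,\Pi_2H(L_1+L_2)\]
and, for $L>0$,
\[\widehat V_{1,1}(L)=8\fb^2\Lambda H(L)+\frac{\fb^2}{L}\int_0^\infty H_1(L,t)\,\frac{t+4\log(4\sinh\frac t4)}{\sinh\frac t4}\,dt+v_N.\]
Here $v_N=0$ for even $N$, $v_N=\frac38$ for $N=1,5$, and $v_N=-\frac18$ for $N=3,7$. In any genus, for Neveu-Schwarz boundary and no punctures, Fourier inversion in $N\in\bz_8$ recovers the volume for each value of the Arf-Brown invariant separately.

\section{Spectral curve}\label{sec:curve}

The kernel $H$ and the function $y$ in \eqref{W} determine each other through
\begin{equation}\label{cos}
\int_{-\infty}^\infty e^{-zt}H(t)\,dt=\frac1{\cos(2\pi z)},\qquad|\re z|<\tfrac14.
\end{equation}
Thus all ten cases share the spectral curve of \cite{NorEnu,SWiJTG}, and differ in the form of their loop equations.

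We first recall how \eqref{loop} arises; compare \cite[Section 4]{SWiJTG}. Put $\mathsf w(z)=\sum_\lambda(z-i\lambda)^{-1}$. Integrate by parts along the vector field $\sum_i(iz+\lambda_i)^{-1}\partial_{\lambda_i}$ in the Dyson cases, and along $\sum_i\lambda_i(z^2+\lambda_i^2)^{-1}\partial_{\lambda_i}$ otherwise. Multiply these fields by $2/\beta$ and $4/\beta$ respectively, that is, by $2r/\varkappa^2$. Apart from the contribution of $U$, the divergence with respect to the eigenvalue density is
\[\mathsf w^2+\Big(1-\frac2\beta\Big)\mathsf w'+\Big(\frac{2\alpha}\beta-1\Big)\frac{\mathsf w}z-\Big(\nu+\frac{2\alpha+2}\beta-2\Big)\frac\nu{z^2},\]
where the last two terms are absent in the Dyson cases. The potential contributes a polynomial multiple of $\mathsf w$ plus a polynomial, and the former is absorbed by adding a polynomial to $W_1$. The field sends $\mathsf w(z_j)$ to
\[\frac{2r}{\varkappa^2}\,\Pi_j\frac{\partial}{\partial z_j}\frac{\mathsf w(z)-\mathsf w(z_j)}{z-z_j}.\]
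Taking cumulants gives \eqref{loop} with
\[-2\fb=\varkappa\Big(1-\frac2\beta\Big),\qquad-2\fa=\varkappa\Big(\frac{2\alpha}\beta-1\Big),\]
and with $\fa=0$ in the Dyson cases. For each column of the table in the introduction, these values agree with \eqref{clock}. In the chiral cases $\alpha+1=\beta$, so $s^2=-\varkappa^2\nu^2$.

\begin{proof}[Proof of Theorem~\ref{main}]
It remains to prove the second part. If $f$ is a point mass at $t\geq0$, then \eqref{cos} gives, on both sides of the imaginary axis,
\[\cl(H*f)(z)-\frac{\cl f(z)}{\cos(2\pi z)}=-\int_{-\infty}^0e^{-zL}H(L-t)\,dL,\qquad0<|\re z|<\tfrac14.\]
The right side is holomorphic in the whole strip $|\re z|<\frac14$, and is smooth and exponentially decreasing in $t$. The case $t\leq0$ is symmetric. By superposition,
\begin{equation}\label{entire}
\cos(2\pi z)\,\cl(H*f_n)-\cl f_n\quad\text{is entire in }z.
\end{equation}

Under $\cl$, the convolution $\int_0^t$ becomes a product, multiplication by $t$ becomes $-\partial_z$, and integration from $0$ becomes division by $z$. The transform of $\Psi(t+L_j)$ in both variables is $-(\cl\Psi(z)-\cl\Psi(z_j))/(z-z_j)$. Hence, after $\hbar\mapsto-\hbar$, the function $2\cl f_n$ is the sum of the terms of \eqref{loop} that do not involve $y$.

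By Theorem~\ref{rec}, $-2\cos(2\pi z)\cl(H*f_n)$ equals $2\hbar^{-1}y\,\cl(\Psi_n-\Psi_n^0)$ after the same substitution. This is the sum of the terms of \eqref{loop} in which $y$ multiplies a stable volume. So \eqref{entire} proves the loop equations at all non-negative orders in $\hbar$.

Three terms of negative order remain. The first is $y^2$, which is entire. For the second, let $\psi$ be the digamma function. The function $\cl\Psi_1^0$ is odd, and for $\re z>0$ it equals $\fa/z+4\fb(\Lambda'-\psi(\frac12+2z))$, where $\Lambda'-\Lambda$ is a constant. Since $\psi(\frac12+2z)-\psi(\frac12-2z)=\pi\tan(2\pi z)$,
\[2y\,\cl\Psi_1^0-2\fb y'-\frac{2\fa y}{z}=4\fb\cos(2\pi z)\big(2\Lambda'-\psi(\tfrac12+2z)-\psi(\tfrac12-2z)\big),\]
which is entire. For the third, $\cl\Psi_2^0$ is $\Pi_2$ applied to the function that equals $-2r/(z-z_2)^2$ when $\re z$ and $\re z_2$ have opposite signs, and vanishes otherwise. Therefore
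\[2y\,\cl\Psi_2^0+2r\Pi_2\frac{\partial}{\partial z_2}\frac{y(z)-y(z_2)}{z-z_2}=2r\Pi_2\sgn(\re z_2)\frac{\partial}{\partial z_2}\frac{\cos(2\pi z)-\cos(2\pi z_2)}{z-z_2},\]
which is also entire.

The stated bounds on the coefficients hold because the stable terms of $\Psi_n$ grow at most polynomially. For uniqueness, let $\Xi$ be the difference of two solutions at the lowest order in $\hbar$ where they differ. By \eqref{loop}, $y\,\Xi$ is entire in $z$. Since $\cos(2\pi z)$ has no zeros on $i\br$, the function $\sgn(\re z)\,\Xi$ is entire. On the unit circle about a point $z_0\in i\br$ we have $|1+(z-z_0)^2|=2|\re z|$. Multiplying by a power of $1+(z-z_0)^2$ and applying the maximum principle shows that this entire function is bounded near $i\br$, uniformly in $z_0$. It is therefore bounded on $\bc$. It tends to zero as $\re z\to\infty$, so $\Xi=0$.
\end{proof}

Like the conjecture of \cite{SWiJTG}, Theorem~\ref{main} concerns the coefficients of the topological expansion, and makes no claim about the sum of the series. By Corollary~\ref{cor}, the coefficients in the class AIII are intersection numbers over $\overline\modm_{g,n+m}$. It would be interesting to find cohomology classes that play the role of the spin classes when $\beta=1$ or $4$.

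\end{document}
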